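# Treeability and weak containment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that treeability of a measure preserving action is determined by its local statistics. An action which weakly contains a free treeable action is treeable, and treeability is an invariant of weak equivalence for all actions, free or not. It follows that a countable group is strongly treeable as soon as its Bernoulli shift is treeable, that strong treeability coincides with measure strong treeability and passes to subgroups, and that the treeable actions form a Borel set. These results come from a straightening theorem for approximate tree structures. The last step of its proof uses a version of the quasi-edges with which Mosher, Sageev and Whyte straightened quasi-actions on trees.

## 1. Introduction

A *treeing* of a countable Borel equivalence relation $E$ is an acyclic Borel graph whose components are the $E$-classes. A probability measure preserving (p.m.p.) action of a countable group $\Gamma$ is *treeable* if its orbit relation has a treeing on an invariant conull set. The group is *strongly treeable* if all of its free p.m.p. actions are treeable.

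Treeable relations play the part of free groups in orbit equivalence theory; for example, a treeing realizes the cost [Gab00]. It is therefore important to know when a treeing for one action yields a treeing for another. Treeings pull back under factor maps between free actions. A much more flexible comparison is Kechris's *weak containment* [Kec10], which asks only that one action imitate the finite statistics of the other up to a small error. Cost is monotone under weak containment for free actions of finitely generated groups [Kec10], and hyperfiniteness is determined by local statistics [Ele12]. Whether treeability is an invariant of weak equivalence has been an open problem; see the survey [BK20].

The difficulty is that an imitation of a treeing is merely a graph which looks like a tree in most balls of some fixed radius. It may have many long cycles, and it need not connect the orbits. No general principle removes such errors. For instance, all free p.m.p. actions of $\mathbf Z$ are weakly equivalent, but only some of their Schreier graphs have a measurable proper 2-coloring.

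Our main result, Theorem 1, says that for trees the errors can be removed, provided that the approximate geodesics stay bounded in probability as the errors tend to zero. Theorem 2 deduces that treeability passes upward under weak containment of free actions and is an invariant of weak equivalence.

There are further applications. Strong treeability can be tested on a single action, the Bernoulli shift. It implies the formally stronger *measure strong treeability* of Conley, Gaboriau, Marks and Tucker-Drob [CGMT21], and it is inherited by subgroups. Treeability is a Borel condition on p.m.p. actions and on subrelations, which answers a question of Kechris [Kec24]. The monotonicity also extends to geometric dimension at least three.

Theorem 1 is analogous to the theorem of Mosher, Sageev and Whyte [MSW03] on quasi-actions on trees. A quasi-action does not permute the edges of a tree. It does permute the *quasi-edges*, the clopen partitions of the space of ends, and a new tree can be built from those. We likewise exchange the edges of an approximate tree for partitions which satisfy exact identities, and then build a tree from the partitions.

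**Contents**

1. Introduction
2. Statements of results
3. Bicombings, quasi-edges and the proof of Theorem 1
4. Application: Weak containment
5. Application: Strongly treeable groups
6. Application: Treeability is a Borel condition
7. Application: Geometric dimension

## 2. Statements of results

### 2.1. Theorem 1: Straightening approximate trees

Let a countable group $\Gamma$ act in a Borel way on a standard Borel space $X$, with orbit relation $E$. Every countable Borel equivalence relation arises like this [FM77]. Let $\mu$ be any Borel probability measure on $X$. We call $E$ *$\mu$-treeable* if it has a treeing on an invariant conull Borel set.

Fix finite symmetric sets $1\in S_1\subset S_2\subset\cdots$ exhausting $\Gamma$, with $S_rS_r\subset S_{r+1}$, and put $B_r(x)=S_rx$.

A *bicombing* is a Borel map $D$ which assigns to each $(u,v)\in E$ a finite integer combination $D(u,v)$ of ordered pairs from the same class, with boundary $v-u$. Here $\partial(p,q)=q-p$. The terminology follows [Min01]. We say that $D$ is

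- *exact on* a subset $A$ of a class if $D(u,w)=D(u,v)+D(v,w)$ for all $u,v,w\in A$;
- *$(r,R)$-bounded at $x$* if $D(u,v)$ is supported in $B_R(x)$ for all $u,v\in B_r(x)$.

Call $(X,\mu)$ *tightly combable* if for all $r$ and $\varepsilon>0$ there is $R$ such that, for all $s$ and $\delta>0$, some bicombing $D$ satisfies
$$
\mu\{x: D\text{ is not }(r,R)\text{-bounded at }x\}<\varepsilon,\qquad
\mu\{x: D\text{ is not exact on }B_s(x)\}<\delta. \tag{$*$}
$$

**Theorem 1 (Straightening approximate trees).** *$E$ is $\mu$-treeable if and only if $(X,\mu)$ is tightly combable.*

The point of the criterion is that each event in $(*)$ can be checked in a finite window.

*Remark.* It is essential that $R$ be independent of $s$ and $\delta$. Consider the product of a free p.m.p. action of $F_2$ with one of $\mathbf Z$. Its orbit relation is an increasing union of treeable relations, so $(*)$ can be satisfied if $R$ is chosen last. But no free p.m.p. action of $F_2\times\mathbf Z$ is treeable [Gab00].

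Several treeability criteria are already known. Chen, Poulin, Tao and Tserunyan [CPTT23] treat locally finite Borel graphs whose components are quasi-trees, and more generally proper wallings. Ishikura [Ish25] treats bounded degree Borel graphs of cohomological dimension one. Chen, Tserunyan and Tucker-Drob [CTT26] treat finite index extensions of treeable relations. Each of these starts from a structure which is correct on entire classes. The bicombings in $(*)$ may fail to be exact at infinitely many places in every class.

### 2.2. Application: Weak containment

A *coloring* is a Borel map to a finite set. Let $a$ and $b$ be p.m.p. actions of $\Gamma$ on $(X,\mu)$ and $(Y,\nu)$. Then $a$ is *weakly contained* in $b$, written $a\preceq b$, if the following holds. For each coloring $f$ of $X$ and each finite $S\subset\Gamma$, the distribution of $(f(\gamma x))_{\gamma\in S}$ is a limit of distributions of $(f'(\gamma y))_{\gamma\in S}$, for colorings $f'$ of $Y$. The actions are *weakly equivalent* if $a\preceq b$ and $b\preceq a$.

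**Theorem 2 (Weak containment).** *Suppose that $a\preceq b$ and that $a$ is treeable. If $a$ is free, or more generally if $\mu(\operatorname{Fix}_a\gamma)=\nu(\operatorname{Fix}_b\gamma)$ for all $\gamma\in\Gamma$, then $b$ is treeable. In particular, treeability is an invariant of weak equivalence for arbitrary p.m.p. actions.*

Some condition on fixed points is needed. The trivial action is weakly contained in its product with any action.

Let $s_\Gamma$ denote the Bernoulli shift on $[0,1]^\Gamma$. Tucker-Drob [TD15] proved that a free p.m.p. action $a$ of an infinite group is weakly equivalent to $a\times s_\Gamma$. So independent random labels never help in constructing a treeing:

**Corollary 3.** *A free p.m.p. action $a$ of an infinite group $\Gamma$ is treeable if and only if $a\times s_\Gamma$ is treeable.*

### 2.3. Application: Strongly treeable groups

Following [CGMT21], call $\Gamma$ *measure strongly treeable* if the orbit relation of every free Borel action of $\Gamma$ is $\nu$-treeable for every Borel probability measure $\nu$. That paper establishes this property for finitely generated planar groups and finitely generated elementarily free groups.

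**Theorem 4 (The Bernoulli shift is a test action).** *For a countable group $\Gamma$ the following are equivalent:*

1. *The Bernoulli shift $s_\Gamma$ is treeable.*
2. *$\Gamma$ is strongly treeable.*
3. *$\Gamma$ is measure strongly treeable.*

Condition (1) says that there is a factor of i.i.d. random tree with vertex set $\Gamma$. The theorem is the counterpart, for treeability, of the theorem of Abért and Weiss [AW13] that Bernoulli shifts of finitely generated groups have maximal cost. It does not assert that a group with one free treeable action is strongly treeable [Gab00, Question VI.2].

**Corollary 5.** *Every subgroup of a strongly treeable group is strongly treeable.*

### 2.4. Application: Treeability is a Borel condition

The p.m.p. actions of $\Gamma$ on $(X,\mu)$ form a Polish space $A(\Gamma,X,\mu)$. Its topology is generated by the maps $a\mapsto\gamma^aA$ into the measure algebra. The subrelations of a p.m.p. relation $E$, modulo null sets, form a Polish space $S(E)$. Its topology is generated by the maps $F\mapsto\{x:(x,Tx)\in F\}$, for $T$ in the full group of $E$ [Kec24]. By its definition, treeability is an analytic condition on either space.

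**Theorem 6.** *The treeable elements of $A(\Gamma,X,\mu)$ form a Borel set. So do the treeable elements of $S(E)$.*

### 2.5. Application: Geometric dimension

Gaboriau's *geometric dimension* [Gab02] can be described as follows. It is at most $n$ if there are a countable-to-one Borel map $p\colon V\to X$ and a Borel simplicial complex of dimension at most $n$ on $V$, each simplex lying over one class, such that the subcomplex on $p^{-1}(C)$ is contractible for almost every class $C$.

**Theorem 7.** *Let $a\preceq b$ satisfy the fixed point condition of Theorem 2, and let $n\ge3$. If the orbit relation of $a$ has geometric dimension at most $n$, then so does that of $b$.*

Theorem 2 is the analogous statement for $n=1$. We do not settle the case $n=2$, where we obtain only the bound $3$.

## 3. Bicombings, quasi-edges and the proof of Theorem 1

### 3.1. Preliminaries

*Borel constructions.* By the Lusin–Novikov theorem, a Borel relation with countable sections is a countable union of graphs of Borel partial functions. Thus images under countable-to-one Borel maps are Borel, quantification over a class preserves Borelness, and choices among countably many objects attached to a point can be made in a Borel way. We also use that a Borel graph of bounded degree has a proper Borel coloring with finitely many colors [KST99, Proposition 4.6].

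*Fillings.* For use in Section 7 we carry out the first step in any degree $n\ge1$. An *$n$-simplex* is an $(n+1)$-tuple of points in one class, with repetitions allowed. Let $C_n$ be the free abelian group on the $n$-simplices, with the usual boundary operator.

An *$n$-filling* is a Borel assignment $\sigma\mapsto D\sigma$ of an $n$-chain in the same class to each $n$-simplex, such that $\partial D\sigma=\partial\sigma$. We extend it linearly. It is *exact on $A$* if $D\partial\tau=0$ for every $(n+1)$-simplex $\tau$ in $A$. It is *$(r,R)$-bounded at $x$* if it sends simplices in $B_r(x)$ to chains supported in $B_R(x)$. Using $n$-fillings in $(*)$ defines *tight combability in degree $n$*. For $n=1$ these are the definitions of §2.1.

A composition of fillings is a filling. If $D$ is exact on $A$, then $D$ kills every $n$-cycle supported in $A$, because the cycle bounds its cone from a point of $A$.

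### 3.2. Removing the errors

**Proposition 8.** *$(X,\mu)$ is tightly combable in degree $n$ if and only if some $n$-filling is exact on the whole class of $\mu$-almost every point.*

*Proof.* Suppose that $D$ is exact on almost every class. Given $r$, the set of points at which $D$ is $(r,R)$-bounded increases to $X$ as $R\to\infty$. So for large $R$ this single filling satisfies $(*)$ for all $s$ and $\delta$.

Conversely, for each $k\ge1$ let $R_k\ge k$ be a radius provided by the definition for $r=k$ and $\varepsilon=2^{-k}$. Having fixed all of these radii, choose $D_k$ satisfying $(*)$ with
$$
r=k,\qquad R=R_k,\qquad s=R_{k+1},\qquad \varepsilon=\delta=2^{-k}.
$$
Put $P_k=D_1D_2\cdots D_k$, so that $D_k$ is applied first.

By the Borel–Cantelli lemma, almost every $x$ has the following property: for all large $k$, the filling $D_k$ is $(k,R_k)$-bounded at $x$ and exact on $B_{R_{k+1}}(x)$. Fix such an $x$, and an $n$-simplex $\sigma$ in its class. For large $k$ the simplex $\sigma$ lies in $B_{k+1}(x)$, so
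$$
z=D_{k+1}\sigma-\sigma
$$
is a cycle supported in $B_{R_{k+1}}(x)$. Hence $D_kz=0$, and
$$
P_{k+1}\sigma=P_k\sigma+P_kz=P_k\sigma .
$$
Thus $P_k\sigma$ is eventually constant. Call its final value $P\sigma$. If $\tau$ is an $(n+1)$-simplex in the class of $x$, then $D_k\partial\tau=0$ for large $k$, and so $P\partial\tau=0$.

This defines an exact filling on the saturation of the set of such $x$, which is an invariant conull Borel set. Elsewhere put $P\sigma=\sigma$. ∎

In degree one the iteration has a geometric meaning. An edge $w$ of the first approximate tree need not separate the class. The edges $e$ of the second approximate tree for which $w$ occurs in $D_1e$ mark out a cut of that better approximation, and $D_1D_2$ records which pairs this cut separates. The cut is then passed to the third approximation, and so on. In the limit it is a true partition of the class, although different partitions may now cross.

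A treeing gives an exact bicombing: orient its edges using a Borel linear order, and let $D(u,v)$ be the signed sum along the geodesic. With Proposition 8, this proves the forward implication of Theorem 1.

For the converse, Proposition 8 lets us discard an invariant null set and assume that there is a bicombing $P$ which is exact on every class. The measure plays no further role. The rest of this section constructs a treeing from $P$. The passage from a linear splitting to cuts goes back to Dunwoody's work on groups [Dun79], and was used for Borel graphs in [Ish25].

### 3.3. Quasi-edges

An *edge* is now any two-element subset of a class. Reduce $P(x,y)$ modulo 2, delete the pairs $(u,u)$, and identify $(u,v)$ with $(v,u)$. We obtain a finite set of edges $c(x,y)$ with
$$
c(x,z)=c(x,y)\,\triangle\,c(y,z). \tag{1}
$$
In particular $c(x,x)=\emptyset$ and $c(x,y)=c(y,x)$. For $x\ne y$ the vertices of odd degree in $c(x,y)$ are $x$ and $y$, so $c(x,y)$ contains a path from $x$ to $y$.

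By (1), each edge $w$ divides its class into at most two parts, with $x$ and $y$ in different parts exactly when $w\in c(x,y)$.

Call a set *$k$-small* if $u\in S_kv$ for any two of its points $u,v$. Let $G_0$ be the graph on $X$ with no edges. For $k\ge1$, let $G_k$ consist of the edges $\{x,y\}$ for which the vertex set of $c(x,y)$ is $k$-small. These Borel graphs have bounded degree, they increase with $k$, and every edge belongs to one of them. For $(x,y)\in E$ define
$$
x\mathrel{E_k}y\iff c(x,y)\subset G_k .
$$
By (1) these are equivalence relations. They increase from equality, which is $E_0$, to $E$. Each $E_k$-class lies in a component of $G_k$.

Fix $k\ge1$, and let $\Omega$ be a component of $G_k$. A *quasi-edge* of $\Omega$ is a partition of its vertices into two nonempty *sides* which is crossed by only finitely many edges of $G_k$. Equivalently, it is a clopen partition of the end compactification of $\Omega$. A quasi-edge is determined by its finite set of crossing edges.

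Suppose that the partition defined by an edge $w$ divides $\Omega$. If $\{x,y\}\in G_k$ crosses it, then $w\in c(x,y)$, so $x,y\in B_k(u)$ for either endpoint $u$ of $w$. Hence $w$ induces a quasi-edge of $\Omega$. Let $Q_\Omega$ be the set of quasi-edges induced in this way. Coding quasi-edges by their crossing edges makes $Q=\bigsqcup_\Omega Q_\Omega$ a standard Borel space.

For $x,y\in\Omega$, let $d(x,y)$ be the number of members of $Q_\Omega$ which separate $x$ from $y$.

**Lemma 9.** *The function $d$ is a finite-valued metric on $\Omega$, and its balls are finite.*

*Proof.* The members of $Q_\Omega$ separating $x$ from $y$ are those induced by the edges of $c(x,y)$. So $1\le d(x,y)\le|c(x,y)|$ for $x\ne y$. The triangle inequality is clear.

Let $q\in Q_\Omega$, and let $\{u,v\}\in G_k$ cross $q$. Every edge inducing $q$ belongs to $c(u,v)$, so there are at most $M=|S_k|^2$ such edges. Therefore $|c(x,y)|\le M\,d(x,y)$.

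Applying (1) along a $G_k$-path from $x$ to $y$ shows that every edge of $c(x,y)$ is $k$-small. Since $c(x,y)$ contains a path from $x$ to $y$, we get $y\in(S_k)^{M d(x,y)}x$. ∎

The *core* of $q\in Q_\Omega$ is the union of all $G_k$-geodesics between endpoints of its crossing edges. It is a finite connected graph containing those edges. The *distortion* of $q$ is the least $j$ for which its core is $j$-small. Two quasi-edges of $\Omega$ are *nested* if a side of one is disjoint from a side of the other.

**Lemma 10.** *There is a Borel map $\kappa\colon Q\to\mathbf N$ such that any two members of the same $Q_\Omega$ with the same value of $\kappa$ are nested.*

*Proof.* We first show that quasi-edges $q,q'$ with disjoint cores $K,K'$ are nested. No edge of $K$ crosses $q'$, so $K$ lies in a side $H'$ of $q'$. Likewise $K'$ lies in a side $H$ of $q$. The set $U=\Omega\setminus(H\cup H')$ misses both cores. An edge leaving $U$ would cross $q$ or $q'$, and so would lie in one of the cores. Thus no edge leaves $U$. As $\Omega$ is connected and $U\ne\Omega$, the set $U$ is empty.

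Next we count, as in [MSW03, §3.4]. If $q$ has distortion $j$ and its core contains $u$, then its crossing edges lie in $B_j(u)$. The number of such $q$ is bounded in terms of $j$. So on the quasi-edges of distortion $j$, the graph joining those whose cores meet has bounded degree. Take a proper Borel coloring of this graph for each $j$, using disjoint sets of colors. ∎

Give $q\in Q$ *rank* 2 if it is induced by some edge outside $G_k$. Otherwise give it rank 1 if it is induced by some edge outside $G_{k-1}$, and rank 0 if not. For $x,y\in\Omega$ we then have
$$
\begin{aligned}
x\mathrel{E_{k-1}}y&\iff\text{only members of $Q_\Omega$ of rank $0$ separate $x$ from $y$},\\
x\mathrel{E_k}y&\iff\text{only members of $Q_\Omega$ of rank at most $1$ separate $x$ from $y$}.
\end{aligned}\tag{2}
$$
The *level* of $q$ is the ordinal $\omega\cdot\operatorname{rank}(q)+\kappa(q)$. Members of $Q_\Omega$ with the same level are nested.

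### 3.4. The dual graph

We use the 1-skeleton of Sageev's dual cube complex [Sag95]. An *orientation* $\xi$ chooses a side $\xi(q)$ of each $q\in Q_\Omega$ so that any two chosen sides meet. Each point of $\Omega$ defines an orientation, by choosing the sides that contain it.

Let $V_\Omega\supset\Omega$ be the set of orientations which differ from a point at only finitely many quasi-edges. Join two of them by an edge *labelled* $q$ if they differ only at $q$.

**Lemma 11.** *Any $\xi,\eta\in V_\Omega$ are joined by a path whose labels are the quasi-edges at which they differ.*

*Proof.* Among the finitely many sides $\xi(q)\ne\eta(q)$, take one, $H=\xi(q)$, which is minimal under inclusion. We claim that replacing $H$ by its complement gives an orientation. If not, then $\xi(q')\subsetneq H$ for some $q'$. Minimality gives $\xi(q')=\eta(q')$. This side is disjoint from $\eta(q)$, which is impossible. Now induct on the number of differences. ∎

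Extend $d$ to $V_\Omega$ by counting differences. By Lemma 9, each $\xi\in V_\Omega$ has a finite nonempty set of nearest points in $\Omega$. Code $\xi$ by the least of these points, in a fixed Borel linear order on $X$, together with the finite set of quasi-edges at which $\xi$ differs from that point. This makes $V=\bigsqcup_\Omega V_\Omega$ a standard Borel space containing $X$, and the labelled graph on $V$ is Borel.

### 3.5. Extracting a tree

At the corresponding stage, [MSW03] applies Dunwoody's tracks. We instead treat the quasi-edges one nested family at a time, which is the method of [CPTT23].

For $\alpha\le\omega\cdot2$, let $F_\alpha$ be the equivalence relation on $V$ which relates two elements of the same $V_\Omega$ if they differ only at quasi-edges of level less than $\alpha$.

**Lemma 12.** *There are treeings $T_\alpha$ of $F_\alpha$ which increase with $\alpha$.*

*Proof.* The relation $F_0$ is equality. At a limit ordinal $F_\alpha$ is the union of the earlier relations, and we take the union of the earlier treeings.

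For the successor step, let $Z\subset V_\Omega$ be an $F_{\alpha+1}$-class. An $F_\alpha$-class in $Z$ is determined by the sides it chooses at level $\alpha$. Join two of these classes if some edge of $V$ joins them, and give the new edge the same label. The resulting graph is connected by Lemma 11.

Each quasi-edge $q$ labels at most one edge of this graph. Indeed, suppose that $\xi,\eta\in Z$ differ only at $q$, and let $q'\ne q$ have level $\alpha$. Then $\xi(q')$ meets both sides of $q$. Since $q$ and $q'$ are nested, only one side of $q'$ does so. Hence $q$ determines the pair of $F_\alpha$-classes. A closed path uses each label an even number of times, so the graph has no cycles.

For each edge of this tree, add to $T_\alpha$ one edge of $V$ representing it. The choice can be made Borel: enumerate the edges labelled $q$ by Borel functions of $q$, and keep the first one in each $F_{\alpha+1}$-class. The result is a treeing of $F_{\alpha+1}$. ∎

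It remains to remove the extra vertices. We do this by contraction, as in [JKL02, Proposition 3.3].

**Lemma 13.** *$E_k$ has a treeing in which every $E_{k-1}$-class is connected.*

*Proof.* By (2), the restrictions of $F_\omega$ and $F_{\omega\cdot2}$ to $X$ are $E_{k-1}$ and $E_k$. Discard the components of $T_{\omega\cdot2}$ which miss $X$. Let $X'$ be the union of the components of $T_\omega$ which meet $X$.

Each vertex outside $X'$ chooses a neighbor which is closer to $X'$ in $T_{\omega\cdot2}$. Each vertex in $X'\setminus X$ chooses a $T_\omega$-neighbor which is closer to $X$ in $T_\omega$. Following these choices defines a Borel retraction $\rho$ onto $X$ with connected fibers. Contracting the fibers turns $T_{\omega\cdot2}$ into a treeing of $E_k$.

Each component of $T_\omega$ in $X'$ is mapped by $\rho$ onto its own intersection with $X$. These intersections are the $E_{k-1}$-classes, which are therefore connected in the new treeing. ∎

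Now let $k$ vary. Let $L_k$ consist of the edges of the treeing in Lemma 13 which join distinct $E_{k-1}$-classes. Within each $E_k$-class, they form a tree on the set of $E_{k-1}$-classes. By induction $L_1\cup\dots\cup L_k$ is a treeing of $E_k$. Hence $\bigcup_kL_k$ is a treeing of $E$, and Theorem 1 is proved. ∎

## 4. Application: Weak containment

### 4.1. Local rules

Let $f$ be a coloring of a Borel $\Gamma$-space. The *$N$-pattern* of a point $x$ consists of the function $\gamma\mapsto f(\gamma x)$ on $S_N$ together with the equivalence relation $\gamma x=\gamma'x$ on $S_N$.

Say that $(Y,\nu)$ *simulates* $(X,\mu)$ if, for every $N$, the distribution of $N$-patterns of any coloring of $X$ is a limit of distributions of $N$-patterns of colorings of $Y$. Neither measure is assumed invariant.

We now encode fillings by colorings. Let $C_n(\Gamma)$ be the free abelian group on $\Gamma^{n+1}$. For $z\in C_n(\Gamma)$, write $z\cdot x$ for its image under $\gamma\mapsto\gamma x$. A *rule of range $t$* is a function $u$ from the $n$-tuples in $S_t$ to $C_n(\Gamma)$. There are countably many rules.

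Suppose that the colors of $f$ are finitely many rules of range $t$ and one blank symbol. Define a filling $D_f$ as follows. Let $\sigma$ have first vertex $x$. Suppose that $f(x)$ is a rule $u$, and that $\sigma=(x,\gamma_1x,\dots,\gamma_nx)$ for some tuple $g=(\gamma_1,\dots,\gamma_n)$ in $S_t$. Take the first such $g$ in a fixed ordering, and put $D_f\sigma=u(g)\cdot x$, provided that this chain has boundary $\partial\sigma$. In all other cases put $D_f\sigma=\sigma$.

**Lemma 14.** *Fix $r,R,s$.*

(a) *If some filling satisfies $(*)$, then so does one of the form $D_f$.*

(b) *Given the range and the finite set of colors, there is $N$ such that the $N$-pattern of $x$ determines whether $D_f$ is $(r,R)$-bounded at $x$ and whether it is exact on $B_s(x)$. The dependence is the same for all $\Gamma$-spaces and all $f$.*

*Proof.* Put $m=\max(r,s)$. Both conditions at $x$ involve only simplices in $B_m(x)$.

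(a) Given $D$, put $t=m+1$. Let $u_x(g)$ be the first chain, in a fixed enumeration of $C_n(\Gamma)$, with
$$
u_x(g)\cdot x=D(x,\gamma_1x,\dots,\gamma_nx).
$$
Given $\eta>0$, choose a finite set $\Sigma$ of rules such that, outside a set of $x$ of measure less than $\eta$, we have $u_v\in\Sigma$ for all $v\in B_m(x)$. Put $f(v)=u_v$ if $u_v\in\Sigma$, and let $f(v)$ be blank otherwise. Since $S_mS_m\subset S_t$, the fillings $D_f$ and $D$ agree on all simplices in $B_m(x)$ for $x$ outside the exceptional set. The inequalities in $(*)$ are strict, so a small $\eta$ suffices.

(b) Let $A$ be the finite set of group elements occurring in the values of the given rules. Choose $N\ge R$ with $(S_t\cup A)S_m\subset S_N$. Suppose that $x$ and $y$ have the same $N$-pattern, for colorings $f$ and $f'$. Then $\theta(\gamma x)=\gamma y$ defines a color-preserving bijection $B_N(x)\to B_N(y)$, which takes $B_j(x)$ onto $B_j(y)$ for $j\le N$. It satisfies $\theta(\gamma v)=\gamma\theta(v)$ for $v\in B_m(x)$ and $\gamma\in S_t\cup A$. It therefore respects every step in the definition of the fillings, and $D_{f'}\theta\sigma=\theta D_f\sigma$ for every simplex $\sigma$ in $B_m(x)$. ∎

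**Proposition 15.** *If $(Y,\nu)$ simulates $(X,\mu)$, and $(X,\mu)$ is tightly combable in degree $n$, then so is $(Y,\nu)$.*

*Proof.* Given $r$ and $\varepsilon$, take the radius $R$ which works for $X$. Given $s$ and $\delta$, choose $D_f$ satisfying $(*)$ on $X$. By Lemma 14(b), $(*)$ is an open condition on the distribution of $N$-patterns. It therefore holds for some $D_{f'}$ on $Y$. ∎

### 4.2. Proof of Theorem 2

**Lemma 16.** *If $a\preceq b$, then $\nu(\operatorname{Fix}_b\gamma)\le\mu(\operatorname{Fix}_a\gamma)$ for every $\gamma$. If equality always holds, then $(Y,\nu)$ simulates $(X,\mu)$.*

*Proof.* Fix a coloring $f$ of $X$, an integer $N$, and $\eta>0$. Refining $f$ by a proper coloring, we may assume that $f(\gamma x)\ne f(x)$ whenever $\gamma\in S_{N+1}$ and $\gamma x\ne x$. Choose $f'$ on $Y$ whose color statistics on $S_{N+1}$ are within $\eta$ of those of $f$ in total variation. For $\gamma\in S_{N+1}$,
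$$
\operatorname{Fix}_b\gamma\subset\{y:f'(\gamma y)=f'(y)\},
$$
and the larger set has measure at most $\mu(\operatorname{Fix}_a\gamma)+\eta$. This proves the inequality.

In the case of equality, these two sets differ in measure by at most $\eta$. Since $\nu$ is invariant, outside a set of measure $|S_N|^2\eta$ we have
$$
\gamma y=\gamma'y\iff f'(\gamma y)=f'(\gamma'y)\qquad(\gamma,\gamma'\in S_N).
$$
The corresponding statement holds everywhere in $X$. So the distributions of $N$-patterns are within $(1+|S_N|^2)\eta$ of each other. ∎

The inequality shows that the fixed point condition holds if $a$ is free, and also if $a$ and $b$ are weakly equivalent. Under that condition $b$ simulates $a$. If $a$ is treeable, then it is tightly combable by Theorem 1. So is $b$, by Proposition 15, and Theorem 1 shows that $b$ is treeable. ∎

## 5. Application: Strongly treeable groups

The next lemma is the random labelling argument of Abért and Weiss [AW13]. We include the proof because we need it for measures which are not invariant.

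**Lemma 17.** *A free Borel $\Gamma$-space $Y$, with any nonatomic Borel probability measure $\nu$, simulates the Bernoulli shift.*

*Proof.* Write the shift as $(\gamma x)(g)=x(g\gamma)$. Fix a coloring $f$ of $[0,1]^\Gamma$ and an integer $N$. After a change on a set of arbitrarily small measure, $f$ depends on finitely many coordinates. The $N$-pattern of a point with trivial stabilizer then depends only on its coordinates in some finite set $W$.

Take finite Borel partitions $\mathcal P_j$ of $Y$, each refining the last, which together separate points. Define a random function $h_j\colon Y\to[0,1]$ by assigning independent uniform values to the cells of $\mathcal P_j$. The map $y\mapsto(h_j(gy))_{g\in\Gamma}$ is equivariant. Pull back $f$ along it.

Fix a pattern. Let $\pi$ be its probability in the Bernoulli shift, and let $Z_j$ be its $\nu$-probability for the random coloring of $Y$.

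For each $y$, the points $gy$ with $g\in W$ eventually lie in distinct cells. Dominated convergence gives $\mathbb E Z_j\to\pi$. Since $\nu$ is nonatomic, almost every pair $y,y'$ lies in distinct orbits. For such a pair all the points of $Wy\cup Wy'$ eventually lie in distinct cells, so $\mathbb E Z_j^2\to\pi^2$.

Thus $Z_j\to\pi$ in probability. There are finitely many patterns, so for large $j$ some realization approximates all of their probabilities. ∎

*Proof of Theorem 4.* The implications (3)⇒(2)⇒(1) are immediate. Assume (1), and let $\nu$ be a probability measure on a free Borel $\Gamma$-space. The orbits of the atoms form a countable set, on which any choice of spanning trees is Borel. Removing this set and renormalizing if any mass remains, we may assume that $\nu$ is nonatomic. Lemma 17, Proposition 15 and Theorem 1 now give (3). ∎

*Proof of Corollary 5.* Let $\Lambda\le\Gamma$, with $\Gamma$ strongly treeable. The restriction of $s_\Gamma$ to $\Lambda$ is the Bernoulli shift with base $[0,1]^{\Gamma/\Lambda}$, which is isomorphic to $s_\Lambda$. A Borel subrelation of a treeable relation is treeable [JKL02, Proposition 3.3]. Hence $s_\Lambda$ is treeable, and Theorem 4 applies. ∎

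## 6. Application: Treeability is a Borel condition

*Proof of Theorem 6.* Fix a countable Boolean algebra $\mathcal A$ generating the Borel sets of $X$. Every coloring can be approximated in measure by one whose color classes lie in $\mathcal A$. By Theorem 1 and Lemma 14, an action is treeable if and only if
$$
\forall r,\varepsilon\ \ \exists R\ \ \forall s,\delta\ \ \exists f\quad D_f\text{ satisfies }(*).
$$
Here $\varepsilon$ and $\delta$ are positive rationals, and $f$ ranges over the countably many colorings by rules whose color classes lie in $\mathcal A$.

It suffices to show that, for fixed $f$, the probability of each $N$-pattern is a Borel function of the action. The set of points with a given pattern is a finite Boolean combination of sets $\gamma^{-1}A$ with $A\in\mathcal A$, and of sets
$$
\{x:\gamma x\ne\gamma'x\}=\bigcup_{A\in\mathcal A}\bigl(\gamma^{-1}A\,\triangle\,\gamma'^{-1}A\bigr).
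$$
Truncating these unions expresses its measure as a pointwise limit of continuous functions. This proves the first assertion.

For the second, write $E$ as the union of the graphs of Borel involutions $T_1,T_2,\dots$ [FM77]. Let $\Gamma$ be the free product of countably many groups of order two. Given $F\in S(E)$, let the $i$th generator act by $T_i$ on $\{x:(x,T_ix)\in F\}$ and trivially elsewhere. This action has orbit relation $F$, and it depends continuously on $F$. The second assertion follows from the first. ∎

## 7. Application: Geometric dimension

By Lemma 16 and Propositions 8 and 15, Theorem 7 follows from the next lemma. Its proof is the Eilenberg–Ganea construction [EG57], carried out with Borel choices.

**Lemma 18.** *For $n\ge3$, the geometric dimension is at most $n$ if and only if some $n$-filling is exact on almost every class.*

*Proof.* Suppose that $p\colon V\to X$ carries a complex $K$ of dimension at most $n$ which is contractible over each class. By induction on degree, choose a Borel chain map $\varphi\colon C_*\to C_*(K)$ which preserves classes and the augmentation. A Borel linear order on $V$ gives a chain map in the other direction,
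$$
\psi(v_0<\dots<v_j)=(pv_0,\dots,pv_j).
$$
Since $C_*$ is acyclic over each class, we can also choose a Borel chain homotopy $h$ with $1-\psi\varphi=\partial h+h\partial$. On $C_n$ put
$$
D=1-\partial h=\psi\varphi+h\partial .
$$
The first formula gives $\partial D=\partial$. The second gives $D\partial=\psi\partial\varphi=0$ on $C_{n+1}$, because $K$ has no $(n+1)$-simplices.

Conversely, let $D$ be exact, and work over one class. Write $Z_j$ for the group of $j$-cycles. The kernel of $D$ is $Z_n$, and $D^2=D$ because $D\sigma-\sigma$ is a cycle. Hence $C_n=Z_n\oplus DC_n$, and $\partial$ maps $DC_n$ isomorphically onto $Z_{n-1}$.

The $\Delta$-complex of all tuples in the class is contractible. Take its $(n-1)$-skeleton. For each $n$-simplex $\sigma$ and each $i\ge1$, attach an $(n-1)$-sphere $s_i(\sigma)$ at the first vertex of $\sigma$. The resulting complex $L$ is $(n-2)$-connected, and
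$$
H_{n-1}(L)=Z_{n-1}\oplus\bigoplus_{i\ge1}s_i(C_n).
$$
Since $n\ge3$, the Hurewicz theorem lets us attach $n$-cells $e_i(\sigma)$, for $i\ge0$, with boundaries
$$
\partial e_0(\sigma)=\partial\sigma+s_1(\sigma-D\sigma),\qquad
\partial e_i(\sigma)=s_i(D\sigma)+s_{i+1}(\sigma-D\sigma)\quad(i\ge1).
$$
This boundary map takes $e_0(DC_n)$ isomorphically to $Z_{n-1}$. It takes $e_i(DC_n)$ isomorphically to $s_i(DC_n)$ for $i\ge1$, and $e_i(Z_n)$ isomorphically to $s_{i+1}(Z_n)$ for $i\ge0$. So it is an isomorphism onto $H_{n-1}(L)$. The new complex is simply connected and acyclic, and hence contractible.

To make the construction simplicial, subdivide $L$, represent each attaching map by a simplicial map from a triangulated sphere, and attach its simplicial mapping cone [Hat02, proof of Theorem 2C.5]. The dimension remains $n$. For each $(\sigma,i)$ there are countably many choices, subject to a Borel condition on the image of the fundamental cycle, so the choices can be made Borel. Finally, let $p$ send each new vertex to the first entry of the tuple from which it arose. This map is countable-to-one. ∎
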